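\documentclass{article}
\usepackage[a4paper,margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{ass}[theo]{Assumption}
\newcommand{\claim}[1]{\par\medskip\noindent\textit{Claim #1.} }
\newcommand{\cproof}{\par\smallskip\noindent\textit{Proof.} }
\newcommand{\uend}{\hfill$\lrcorner$\par\medskip}
\newcommand{\case}[1]{\par\medskip\noindent\textit{Case #1:} }
\newcommand{\CC}{\mathcal C}
\newcommand{\CA}{\mathcal A}
\newcommand{\tw}{\operatorname{tw}}
\setlist[enumerate]{label=(\arabic*)}

\begin{document}
\title{Local Certification of Minor-Closed Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every minor-closed class of graphs has a proof labelling scheme with certificates of $O(\log n)$ bits. The bound is optimal, and it answers a question of Feuilloley, Fraigniaud, Montealegre, Rapaport, R\'emila and Todinca. We also give a distributed algorithm that decides membership in such a class in $\Delta\cdot(\log n)^{O(1)}$ rounds of the CONGEST model, where $\Delta$ is the diameter.

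Both results come from a process that tries to make a graph quasi-connected, in a sense reminiscent of Grohe's quasi-4-connected graphs. On a graph with an excluded minor, the process consumes the whole graph in logarithmically many rounds. We show that each round can be certified with a constant number of bits per vertex.
\end{abstract}

\section{Introduction}

It is cheap to convince a network that it is a tree: tell each vertex the name of a root and its distance from that root, and let neighbours compare what they were told. Korman, Kutten and Peleg~\cite{kkp} turned this observation into a general notion of distributed proof. G\"o\"os and Suomela~\cite{gs} singled out the properties that have such proofs of logarithmic size as a natural complexity class.

Let us make this precise. A \emph{network} is a connected graph whose $n$ vertices carry distinct identifiers of $O(\log n)$ bits. A prover gives every vertex a bit string, its \emph{certificate}. A \emph{verifier} is an algorithm by which a vertex accepts or rejects, knowing only its identifier, its certificate and the certificates of its neighbours. A class $\CC$ of graphs has a \emph{proof labelling scheme of size $f(n)$} if there is a verifier with the following two properties. On every network in $\CC$, some assignment of certificates of at most $f(n)$ bits makes all vertices accept. On every network outside $\CC$, each assignment of certificates makes some vertex reject.

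Feuilloley, Fraigniaud, Montealegre, Rapaport, R\'emila and Todinca found schemes of size $O(\log n)$ for planar graphs and for graphs of bounded genus~\cite{planar,genus}, and they asked whether all minor-closed classes have such schemes. The question is also discussed in~\cite{bfp,el,survey}. The difficulty is that an embedding is a witness of planarity, whereas no comparable witness is known for the absence of, say, a $K_6$-minor. The structure theorem of Robertson and Seymour does not supply one, because the structure it describes is necessary for excluding a given minor but not sufficient. We answer the question.

\begin{theo}[Certification Theorem]\label{theo:main}
Every minor-closed class of graphs has a proof labelling scheme of size $O(\log n)$.
\end{theo}

For every $q\ge3$, the class of $K_q$-minor-free graphs requires $\Omega(\log n)$ bits~\cite{planar}, so the bound is optimal.

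Our approach resembles the idea behind Grohe's quasi-4-connected components~\cite{grohe}. Hexagonal grids show that one cannot sensibly get rid of all separations of order $3$ in a graph. Grohe's remedy is to tolerate those that cut off only one vertex, and to eliminate the others by passing to a \emph{minor}, obtained by contracting a matching and shrinking the small sides of separations. We consider separations of all orders. A separation of order $t$ is tolerated if it cuts off at most $Kt$ vertices, for a constant $K$. Behind any other separation we can delete or contract an edge without affecting membership in the class, whatever the other side looks like. Now a graph with an excluded minor always has linearly many separations of bounded size that are not tolerated. Thus, where Grohe's process ends with a highly connected component, ours ends with nothing, and it does so after $O(\log n)$ parallel rounds. The run of the process is the missing witness.

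Since every round passes to a minor, the network can simulate the graphs that arise. Doing so directly costs $O(\log n)$ bits for each round. The second ingredient of the proof is a way of naming the vertices of these graphs that lowers the cost to $O(1)$ bits per round. We state it as a Simulation Theorem (Theorem~\ref{theo:sim}) once the definitions are in place.

The network can also run the process without a prover. In the CONGEST model, computation proceeds in synchronous rounds, and in each round a vertex may send $O(\log n)$ bits to each neighbour.

\begin{theo}[Decision Theorem]\label{theo:congest}
For every minor-closed class $\CC$ there is a randomised CONGEST algorithm that runs in $\Delta\cdot(\log n)^{O(1)}$ rounds on networks of diameter $\Delta$, accepts every network in $\CC$ with high probability, and never accepts a network outside $\CC$.
\end{theo}

Note that $\Omega(\Delta)$ rounds are needed even to tell a path from a cycle.

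\subsection{Related work}

Esperet and L\'ev\^eque~\cite{el} gave a short proof of the result for bounded genus. Bousquet, Feuilloley and Pierron~\cite{bfp} obtained logarithmic schemes for $H$-minor-free graphs when $H$ has at most four vertices, and for a few further small $H$. For monadic second-order properties of graphs of bounded tree width, a bound of $O(\log^2n)$ was proved in~\cite{fmrt} and improved to $O(\log n)$ by Cook, Kim and Masa\v r\'ik~\cite{ckm}. This covers the classes that exclude a planar minor. For arbitrary minor-closed classes there are \emph{approximate} schemes, which only have to reject graphs that are far from the class~\cite{elek,en}. We know of no earlier exact scheme of polylogarithmic size for $K_6$-minor-free graphs or for linklessly embeddable graphs. Running times as in Theorem~\ref{theo:congest} were known for planarity~\cite{gh16} and for approximating bounded tree width~\cite{li}.

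Several techniques of this paper have their origin elsewhere. Recognising graphs by local reductions goes back to~\cite{acps} and, in parallel form, to~\cite{bh}, in both cases for bounded tree width. Our Lemma~\ref{lem:qc} is a variant of the theorem of Baste, Sau and Thilikos~\cite{bst} that minor-free boundaried graphs have equivalent graphs of size linear in the boundary. We need the smaller graph to be a special kind of minor, and we get this by combining their argument with well-quasi-ordering; compare the protrusion replacement of~\cite{flms}. Shrinking a minor-free graph by merging twins and adjacent vertices of low degree is an idea from~\cite{nstw}. Labels that spend constantly many bits on each step of a parallel contraction sequence appear in the adjacency labelling scheme for bounded twin-width~\cite{tww}.

Adjacency labelling of minor-closed classes (see~\cite{adj}) is nevertheless a different problem from ours. There the labels are trusted, and the graph is promised to lie in the class.

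\section{Preliminaries}

Graphs are finite and simple. We write $|G|$ and $\|G\|$ for the numbers of vertices and edges of $G$, and $\tw(G)$ for its tree width. For $W\subseteq V(G)$, the set of vertices outside $W$ with a neighbour in $W$ is $N^G(W)$, or just $N(W)$. As in~\cite{grohe}, a \emph{separation} is a partition $(Y,S,Z)$ of $V(G)$ into possibly empty sets with no edge between $Y$ and $Z$. Its \emph{order} is $|S|$. A \emph{model} of $H$ in $G$ assigns disjoint connected \emph{branch sets} in $G$ to the vertices of $H$, such that the branch sets of adjacent vertices are joined by an edge.

We use the following well-known results.

\begin{fact}[\cite{mader}]\label{f:sparse}
For every $q$ there is an integer $c_0$ such that $\|G\|\le c_0|G|$ for all $K_q$-minor-free graphs $G$.
\end{fact}

\begin{fact}[\cite{ast,lt}]\label{f:hyp}
For all $q$ and $\varepsilon>0$ there is an $s$ such that every $K_q$-minor-free graph $G$ has a set $S$ of at most $\varepsilon|G|$ vertices for which all components of $G\setminus S$ have at most $s$ vertices.
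\end{fact}

\begin{fact}[\cite{gm2}]\label{f:tw}
For every graph $G$ and $B\subseteq V(G)$ there is a separation $(Y,S,Z)$ of order at most $\tw(G)+1$ with $|B\cap Y|,|B\cap Z|\le\frac23|B|$.
\end{fact}

\begin{fact}[Graph Minor Theorem, with labels \cite{gm20,gm23}]\label{f:wqo}
Let $G_1,G_2,\ldots$ be graphs whose vertices have labels from a fixed finite set. Then for some $i<j$ there is a model of $G_i$ in $G_j$ in which the branch set of each vertex $v$ contains a vertex with the same label as $v$.
\end{fact}

Both theorems are trivial for the class of all graphs and for a class that does not contain $K_1$. Moreover, networks are connected, so we may replace a class by the class of all graphs whose components belong to it. This justifies the following assumption, which holds throughout the paper.

\begin{ass}\label{ass}
$\CC$ is a minor-closed class that contains $K_1$, does not contain $K_q$, and is closed under disjoint unions.
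\end{ass}

All constants may depend on $\CC$. By Fact~\ref{f:wqo}, the class $\CC$ is defined by finitely many excluded minors.

\section{Quasi-Connectivity}

\subsection{Safe Moves}

A \emph{boundaried graph} is a pair $(F,B)$ of a graph $F$ and a set $B\subseteq V(F)$. The vertices outside $B$ are \emph{inner}. A \emph{context} is a graph $J$ such that $V(J)\cap V(F)=B$ and $B$ is independent in $J$. Two boundaried graphs $(F,B)$ and $(F',B)$ with $F[B]=F'[B]$ are \emph{equivalent} if
\[
F\cup J\in\CC\iff F'\cup J\in\CC
\]
for every $J$ that is a context for both. The names of inner vertices play no role.

A \emph{move} of $(F,B)$ either deletes an edge with at least one inner endvertex or contracts an edge with two inner endvertices. It is \emph{safe} if the result is equivalent to $(F,B)$.

\begin{lem}\label{lem:basic}
Let $(F,B)$ be a boundaried graph.
\begin{enumerate}
\item Suppose that a sequence of moves and deletions of isolated inner vertices turns $(F,B)$ into an equivalent boundaried graph. If its first step is a move, then this move is safe.
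\item Let $(Y,S,Z)$ be a separation of $F$ with $Y\cap B=\emptyset$. Then every safe move of $(F[Y\cup S],S)$ is a safe move of $(F,B)$.
\item Let $Q_1,\ldots,Q_m\subseteq V(F)$ be pairwise disjoint, and for each $j$ let $B_j\supseteq N^F(Q_j)$ be a vertex set disjoint from $Q_1\cup\ldots\cup Q_m$. Let $F'$ arise from $F$ by performing one safe move of $(F[Q_j\cup B_j],B_j)$ for each $j$. Then $F\in\CC$ if and only if $F'\in\CC$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $F'$ be the graph after the first step and $F''$ the final graph. For every context $J$, the graph $F''\cup J$ is a minor of $F'\cup J$, which is a minor of $F\cup J$. So if the first and the last of these three graphs are both in $\CC$, or both outside, then the same holds for the middle one.

For (2), let $J$ be a context for $(F,B)$. Let $J'$ be $(F\setminus Y)\cup J$ without the edges inside $S$, all of which belong to $F$. Then $J'$ is a context for $(F[Y\cup S],S)$ and $F\cup J=F[Y\cup S]\cup J'$. The same identity holds after the move.

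For (3), perform the moves one at a time. The $j$th move changes neither $F[Q_k\cup B_k]$ nor the neighbourhood of $Q_k$ for $k\neq j$. Hence we may apply (2) to each move in turn, with the empty boundary and the empty context.
\end{proof}

Since $\CC$ has finitely many excluded minors, it is definable in monadic second-order logic. Courcelle's recognisability theorem therefore gives the following.

\begin{lem}[\cite{courcelle}]\label{lem:index}
For every finite set $B$, the boundaried graphs $(F,B)$ fall into finitely many equivalence classes.
\end{lem}

We also need the irrelevant vertex theorem of Robertson and Seymour~\cite{gm13,gm22}, in the version for boundaried graphs due to Baste, Sau and Thilikos.

\begin{theo}[\cite{bst}]\label{theo:irr}
For all $q,h$ there is a $c$ with the following property. If $(F,B)$ is a boundaried graph such that $F$ is $K_q$-minor-free and $\tw(F)>c\cdot\max\{1,\sqrt{|B|}\}$, then there is an inner vertex $v$ such that for every context $J$, the graphs $F\cup J$ and $(F\setminus v)\cup J$ have the same minors with at most $h$ vertices.
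\end{theo}

This statement joins two results of~\cite{bst}. The first (in Section~4 of that paper) says that in a $K_q$-minor-free graph of large tree width $w$, a set must have size $\Omega(w^2)$ in order to affect all homogeneous flat walls of a given height. The second (in Section~5) says that the centre of a sufficiently high homogeneous flat wall that is not affected by $B$ is irrelevant in every context.

\subsection{Reduced Graphs}

A boundaried graph $(F,B)$ is \emph{reduced} if $F\in\CC$, no inner vertex is isolated, and there is no safe move. In a quasi-4-connected graph, a separation of order $3$ cuts off at most one vertex. Reduced graphs have an analogous property for every order.

\begin{lem}[Quasi-Connectivity Lemma]\label{lem:qc}
There is an integer $K\ge1$ such that for every reduced $(F,B)$ and every separation $(Y,S,Z)$ of $F$ with $Y\cap B=\emptyset$,
\[
|Y|\le K|S|.
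\]
\end{lem}

\begin{proof}
For real $t\ge0$, let $\sigma(t)$ be the supremum of the numbers of inner vertices of reduced graphs with at most $t$ boundary vertices. By Lemma~\ref{lem:basic}(2), the graph $(F[Y\cup S],S)$ is reduced. So it suffices to prove $\sigma(t)\le Kt$ for all integers $t\ge0$.

If $F\in\CC$ and $B=\emptyset$, then every move is safe, because $\CC$ is closed under disjoint unions. Hence $\sigma(0)=0$.

\claim{1} $\sigma(t)$ is finite for every $t$.

\cproof Otherwise there are reduced graphs $(F_1,B),(F_2,B),\ldots$ with a common boundary and $|F_1|<|F_2|<\cdots$. By Lemma~\ref{lem:index} we may assume that they are all equivalent, and in particular that they agree on $B$. Label each vertex of $F_i\setminus B$ by its set of neighbours in $B$, and choose $i<j$ by Fact~\ref{f:wqo}. We obtain $F_i$ from $F_j$ by removing the inner vertices outside the branch sets, contracting the branch sets, and deleting surplus edges. This can be done by a nonempty sequence of moves and deletions of isolated inner vertices. As $F_j$ has no isolated inner vertex, the first step is a move. It is safe by Lemma~\ref{lem:basic}(1), a contradiction.\uend

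\claim{2} There is an $a\ge1$ such that $\tw(F)+1\le a\sqrt t$ whenever $t\ge 1$ and $(F,B)$ is reduced with $|B|\le t$.

\cproof Let $h$ bound the orders of the excluded minors of $\CC$, take $c$ from Theorem~\ref{theo:irr}, and let $a:=c+1$. If the bound fails, then $(F\setminus v,B)$ is equivalent to $(F,B)$ for some inner vertex $v$. This vertex is incident with an edge, and deleting that edge is safe by Lemma~\ref{lem:basic}(1).\uend

Let $t_0:=1000a^2$ and $K:=\max\{1,\sigma(t_0)\}$. Then $\sigma(t)\le Kt$ for $1\le t\le t_0$, and the next claim completes the proof.

\claim{3} $\sigma(t)\le K(t-9a\sqrt t)$ for all real $t\ge t_0/3$.

\cproof We use induction on $\lfloor t\rfloor$. For $t_0/3\le t\le t_0$ we have $t-9a\sqrt t\ge t/2\ge1$, and the claim holds by the choice of $K$.

Let $t>t_0$, and let $(F,B)$ be reduced with $|B|\le t$. Take $(Y,S,Z)$ from Fact~\ref{f:tw}. By Claim~2 we have $|S|\le a\sqrt t$. Let $u_1:=\max\{|B\cap Y|,t/3\}$ and $u_2:=t-u_1$. Both numbers lie between $t/3$ and $2t/3$, and $u_2\ge|B\cap Z|$. For $t_i:=u_i+a\sqrt t$ we get
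\[
t/3\le t_i\le 3t/4,\qquad t_1+t_2=t+2a\sqrt t,\qquad \sqrt{t_1}+\sqrt{t_2}\ge\tfrac43\sqrt t .
\]
By Lemma~\ref{lem:basic}(2), the graph $F[Y\cup S]$ with boundary $S\cup(B\cap Y)$ is reduced. Thus $|Y\setminus B|\le\sigma(t_1)$, and similarly $|Z\setminus B|\le\sigma(t_2)$. By induction, the number of inner vertices of $(F,B)$ is at most
\[
\sigma(t_1)+\sigma(t_2)+a\sqrt t\le K\big(t+2a\sqrt t-12a\sqrt t\big)+a\sqrt t\le K(t-9a\sqrt t).\qedhere
\]
\end{proof}

We fix this $K$ for the rest of the paper.

\begin{cor}\label{cor:move}
Let $(F,B)$ be a boundaried graph with $F\in\CC$ that has more than $K|B|$ non-isolated inner vertices. Then it has a safe move.
\end{cor}

\begin{proof}
Let $Y$ be the set of non-isolated inner vertices. By Lemma~\ref{lem:qc}, applied to the separation $(Y,B,\emptyset)$, the graph $(F[Y\cup B],B)$ is not reduced. So it has a safe move, and we apply Lemma~\ref{lem:basic}(2).
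\end{proof}

\subsection{Packing Separations}

Next we show that graphs with an excluded minor violate the conclusion of Lemma~\ref{lem:qc} in linearly many places. The typical violations are a large square in a grid and a large set of vertices of degree $3$ in $K_{3,n}$. The second example explains why we allow disconnected sets.

\begin{lem}[Packing Lemma]\label{lem:pack}
There are integers $d,r\ge1$ such that every $K_q$-minor-free graph $G$ has at least $|G|/(2r)$ pairwise disjoint and pairwise non-adjacent vertex sets $Q$ satisfying the following conditions.
\begin{enumerate}[label=\textup{(P.\arabic*)},leftmargin=*]
\item $|Q|\le r$, and all vertices in $Q$ have degree at most $d$.
\item\label{p2} Every component of $G[Q]$ has neighbourhood $N(Q)$.
\item\label{p3} $|Q|>(K+1)|N(Q)|$.
\end{enumerate}
\end{lem}

\begin{proof}
For $S\subseteq V(G)$, let $\mathcal B(S)$ be the set of all neighbourhoods of components of $G\setminus S$.

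\claim{1} There is a constant $c_1$ such that $\sum_{B\in\mathcal B(S)}|B|\le c_1|S|$ for all $S$.

\cproof For each nonempty $B\in\mathcal B(S)$ choose one component with neighbourhood $B$. Start with the edgeless graph on $S$ and go through these sets $B$. If $B$ contains two vertices that are not yet adjacent, join one such pair. The resulting graph is a minor of $G$, since each edge can be routed through its own component. By Fact~\ref{f:sparse} it has at most $c_0|S|$ edges and is $2c_0$-degenerate, so it has at most $2^{2c_0}|S|$ nonempty cliques. Each $B$ has contributed an edge or is a clique. Hence we have chosen $O(|S|)$ components. Contracting each of them to a vertex and deleting the other components gives a minor of $G$ with $O(|S|)$ vertices and at least $\sum_B|B|$ edges. Now apply Fact~\ref{f:sparse} again.\uend

Choose $\varepsilon>0$ with $(1+(K+1)c_1)\varepsilon\le1/2$, and let $d:=\lceil4c_0/\varepsilon\rceil$. At most $\varepsilon|G|/2$ vertices have degree greater than $d$. By Fact~\ref{f:hyp}, there is a set $S$ of at most $\varepsilon|G|$ vertices that contains them all and leaves only components with at most $s$ vertices, for a constant $s$. Every $B\in\mathcal B(S)$ then has at most $sd$ elements. Let $r:=(K+1)sd+s$.

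For each $B\in\mathcal B(S)$, collect components with neighbourhood $B$ until their union has more than $(K+1)|B|$ vertices. Declare this union to be a set $Q$, and repeat for as long as possible. The sets obtained satisfy (P.1)--(P.3). For each $B$, at most $(K+1)|B|$ vertices are left over. By Claim~1 and the choice of $\varepsilon$, the sets $Q$ cover at least half of the vertices of $G$.
\end{proof}

\section{Towers}

This section is independent of the class $\CC$. We show how a network can run a verifier on a whole sequence of its quotients at once.

\subsection{Towers and Their Verifiers}

Let $G$ be a network. A \emph{tower of height $L$} on $G$ is an injective mapping $x$ from $V(G)$ to the words of length $L$ over the positive integers. For $0\le i\le L$, let $x_i(v)$ be $x(v)$ without its last $i$ letters. The words $x_i(v)$ are the \emph{nodes of level $i$}. The \emph{class} of such a node $\alpha$ is $\{v\mid x_i(v)=\alpha\}$. If $i<L$, then removing the last letter of $\alpha$ gives its \emph{parent}. Let $G_i$ be the graph on the nodes of level $i$ in which distinct nodes are adjacent if an edge of $G$ joins their classes. All $G_i$ are connected, $G_0$ is isomorphic to $G$, and $G_L$ has one vertex.

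A \emph{record} is a finite sequence whose entries are bits or words. Suppose that every node has been given a record. The \emph{view} of a node $\alpha$ of level $i$ consists of $i$, the word $\alpha$, its record, and the neighbours of $\alpha$ in $G_i$ with their records. A \emph{tower verifier} is an algorithm by which a node accepts or rejects, knowing its own view and that of its parent, if it has one. We say that a verifier or tower verifier \emph{accepts} if it does so at all vertices or nodes, respectively.

Fix integers $D,\rho\ge1$. A node of level $i$ is \emph{low} if its degree in $G_i$ is at most $D$, and \emph{high} otherwise. The tower is \emph{$D$-good} if it satisfies the following conditions.
\begin{enumerate}[label=(T.\arabic*),leftmargin=*]
\item\label{t1} Only the letters $1,\ldots,D+1$ occur.
\item\label{t2} The parent of a low node is low.
\item\label{t3} The class of a high node consists of one vertex.
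\item\label{t4} One can add edges to $G$, called \emph{links}, so that all classes become connected, every vertex is incident with at most $2D$ links, and the endvertices of each link have a common neighbour in $G$.
\end{enumerate}
A node $\beta$ is \emph{$\rho$-close} to a node $\alpha$ of the same level $i$ if $G_i$ has a path of length at most $\rho$ from $\alpha$ to $\beta$ on which all nodes other than $\beta$ are low. Records are \emph{$\rho$-short} if the record of each node $\alpha$ has at most $\rho$ entries, and every word among them is a node that is $\rho$-close to $\alpha$.

\begin{theo}[Simulation Theorem]\label{theo:sim}
For all $D,\rho$ and every tower verifier $\CA$ there is a verifier $\CA^*$ such that the following holds for every network $G$ of order $n$.
\begin{enumerate}
\item If $\CA^*$ accepts $G$ with some certificates, then $\CA$ accepts some tower on $G$ with some records.
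\item If $\CA$ accepts a $D$-good tower of height $L$ on $G$ with $\rho$-short records, then $\CA^*$ accepts $G$ with certificates of $O(L+\log n)$ bits.
\end{enumerate}
\end{theo}

\subsection{Compressing the Views}

A single short record may contain a word of length $L$. The point of the next lemma is that the words needed on different levels overlap.

\begin{lem}\label{lem:compress}
Consider a $D$-good tower of height $L$ with $\rho$-short records, and let $v\in V(G)$. Then the nodes $x_0(v),\ldots,x_L(v)$, their records, and the views of those among them that are low can together be encoded with $O(L+1)$ bits.
\end{lem}

\begin{proof}
Let $W_i$ be the set of nodes that are $(\rho+1)$-close to $x_i(v)$. Then $|W_i|\le(D+1)^{\rho+1}$, and all words that we have to store for level $i$ belong to $W_i$.

Let $i<L$ and $\beta\in W_i$, and take a path witnessing this. Replace each node of the path by its parent and omit immediate repetitions. We obtain a walk of length at most $\rho+1$ from $x_{i+1}(v)$ to the parent of $\beta$. By \ref{t2}, all its nodes except possibly the last are low. So the parent of $\beta$ lies in $W_{i+1}$.

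Thus $W_0\cup\ldots\cup W_L$ is closed under prefixes. We encode it from level $L$ downwards, giving for each word of $W_i$ the position of its parent in $W_{i+1}$ and its last letter. By \ref{t1}, this takes $O(1)$ bits per level. Afterwards, any word in $W_i$ can be specified by its position, again with $O(1)$ bits. The data for level $i$ consist of $O(1)$ bits and such words.
\end{proof}

\subsection{Verifying the Views}

\begin{proof}[Proof of the Simulation Theorem~\ref{theo:sim}]
We first deal with the links. Every vertex gets a \emph{base certificate}, described below, that includes its identifier, and it checks that this identifier is correct. In addition, it gets a list of its links. The entry for a link contains a copy of the base certificate of the other endvertex and the identifier of a common neighbour, the \emph{relay}. The vertex checks that the relay is one of its neighbours. The relay checks that the other endvertex is a different neighbour, that this neighbour lists the same link, and that the copy is correct.

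If these checks succeed, then the lists describe a graph $G^+\supseteq G$ in which every vertex knows the base certificates of all its neighbours. By \ref{t4}, the honest prover loses only a constant factor in the certificate size.

The base certificates describe a rooted spanning tree $T$ of $G^+$ in the usual way~\cite{kkp}. Each vertex is told the identifier of the root, its depth, and the identifier of its parent in $T$. It checks that its neighbours name the same root, that its depth is $0$ exactly if it is the root, and that otherwise its parent is a neighbour in $G^+$ whose depth is smaller by one.

Furthermore, the base certificate of $v$ encodes a word $x(v)$. Neighbours check that their words have the same length $L$, and we define $x_i(v)$ and the classes as before. Finally, for each level $i$ the base certificate encodes a record $R_i(v)$, a set $A_i(v)$ of letters, and optionally two sets $\Lambda_i(v),P_i(v)$ of pairs, each consisting of a word and a record.

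Call $v$ an \emph{$i$-top} if it is the root of $T$ or its parent $u$ in $T$ has $x_i(u)\ne x_i(v)$. The \emph{$i$-children} of $v$ are its children $w$ in $T$ with $x_i(w)=x_i(v)$. The vertex $v$ checks the following for all $i$.
\begin{enumerate}[label=(\roman*)]
\item No neighbour $u$ of $v$ in $T$ has $x(u)=x(v)$.
\item If $i\ge1$, then $A_i(v)$ is the \emph{disjoint} union of the sets $A_i(w)$ for the $i$-children $w$ and, if $v$ is an $(i-1)$-top, the set consisting of the last letter of $x_{i-1}(v)$.
\item If $u$ is a neighbour of $v$ in $T$ with $x_i(u)=x_i(v)$, then $R_i(u)=R_i(v)$, the optional sets are present at both vertices, and $\Lambda_i(u)=\Lambda_i(v)$.
\item If the optional sets are present, then $P_i(v)$ is the union of the sets $P_i(w)$ for the $i$-children $w$ and the set
\[
\big\{(x_i(u),R_i(u))\mid uv\in E(G),\ x_i(u)\ne x_i(v)\big\}.
\]
If moreover $v$ is an $i$-top, then $P_i(v)=\Lambda_i(v)$.
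\end{enumerate}
Suppose that all checks succeed.

\claim{1} Every class is connected in $T$.

\cproof We use downward induction on the level. The only class of level $L$ is $V(G)$. If a class of level $i\ge1$ is connected in $T$, then (ii) shows that the words $x_{i-1}(w)$, for the $(i-1)$-tops $w$ in this class, have distinct last letters. So each class of level $i-1$ contains only one $(i-1)$-top. As each of its components in $T$ contains one, it is connected.\uend

By Claim~1 and (i), the mapping $x$ is injective and hence a tower. By (iii), $R_i$ is constant on the classes of level $i$, so each node has a well-defined record. If $\Lambda_i(v)$ is present, then by (iii) and (iv) it is exactly the set of neighbours of $x_i(v)$ in $G_i$ with their records. If it is absent, then by (iii) the class of $x_i(v)$ is $\{v\}$, and $v$ can read this set off the certificates of its neighbours. Hence $v$ knows the true views of $x_0(v),\ldots,x_L(v)$. As its last check, it runs $\CA$ at all of these nodes. This proves (1).

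For (2), take the links from \ref{t4}. Working upwards through the levels, extend spanning trees of the classes of one level to spanning trees of the classes of the next. This yields a spanning tree $T$ of $G^+$ in which all classes are connected. Give each $v$ the true word and records. Provide the optional sets exactly when $x_i(v)$ is low, with $\Lambda_i(v)$ the true set of neighbours and their records. This is consistent with (iii) by \ref{t3}. Define $A_i(v)$ and $P_i(v)$ by the recursions in (ii) and (iv), and let $A_0(v):=\emptyset$. The unions in (ii) are disjoint because each class has one top, and all checks succeed.

The tree takes $O(\log n)$ bits. The word, the records and the sets $\Lambda_i(v)$ take $O(L+1)$ bits by Lemma~\ref{lem:compress}. The sets $A_i(v)\subseteq\{1,\ldots,D+1\}$ and $P_i(v)\subseteq\Lambda_i(v)$ take $O(1)$ bits per level.
\end{proof}

\section{Certifying Membership}

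Let $d,r$ be the constants of the Packing Lemma~\ref{lem:pack}, and let $D:=2d$.

\subsection{The Tower of a Graph}\label{sec:tower}

Let $G\in\CC$ be a network of order $n$. We construct graphs $G_0,G_1,\ldots$, each obtained from the previous one by merging sets of vertices, together with spanning subgraphs $F_i\subseteq G_i$. The safe moves take place in $F_i$. An edge deleted from $F_i$ stays in $G_i$, because Lemma~\ref{lem:compress} relies on adjacent nodes having equal or adjacent parents. We maintain that $G_i$ is a connected minor of $G$, up to isomorphism, and that $F_i\in\CC$.

Let $G_0:=F_0:=G$. If $|G_i|=1$, we stop and let $L:=i$. Otherwise, call a vertex \emph{idle} if it is isolated in $F_i$, and apply the Packing Lemma to $G_i$. For each of the resulting sets $Q$, with $B:=N^{G_i}(Q)$, we act according to the first case that applies.

\case{1} Some idle vertex in $Q$ is adjacent in $G_i$ to another vertex in $Q$.\\
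We merge these two vertices.

\case{2} $Q$ contains more than $|B|$ idle vertices.\\
Each of them is a component of $G_i[Q]$, so by \ref{p2} they all have neighbourhood $B$. As $G_i$ is connected and $|G_i|\ge2$, we have $B\ne\emptyset$, and hence there are at least two of them. Choose $y\in B$.
\begin{enumerate}[label=(\alph*)]
\item If $y$ has degree at most $D$ in $G_i$, we merge all idle vertices of $Q$ with $y$.
\item Otherwise we merge two idle vertices of $Q$ with each other.
\end{enumerate}

\case{3} Neither of the previous cases applies.\\
By \ref{p3}, more than $K|B|$ vertices in $Q$ are not idle. By Corollary~\ref{cor:move}, $(F_i[Q\cup B],B)$ has a safe move, and we choose one. If it contracts an edge, we merge the endvertices of that edge.

\medskip
Let $G_{i+1}$ be the result of all these merges. Different sets $Q$ may merge vertices with the same $y$ in Case~2(a); otherwise the merges are disjoint. Let $F_{i+1}$ be the spanning subgraph of $G_{i+1}$ formed by the images of those edges of $F_i$ that are neither deleted nor contracted by a chosen move.

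A merge in Case~2(b) amounts to deleting a vertex, and all other merges contract edges of $G_i$. So $G_{i+1}$ is a connected minor of $G$. Therefore it belongs to $\CC$, and so does its subgraph $F_{i+1}$.

For each vertex of $G_{i+1}$, number the vertices of $G_i$ that were merged into it by $1,2,\ldots$. Name the vertex of $G_L$ by the empty word, and name a vertex of $G_i$ by appending its number to the name of its image in $G_{i+1}$. This defines a tower on $G$ whose graphs are the $G_i$.

\begin{lem}\label{lem:good}
This tower is $D$-good and has height $O(\log n)$. Furthermore, every edge of $G_i$ between two high nodes belongs to $F_i$.
\end{lem}

\begin{proof}
Each set $Q$ lowers $|G_i|+\|F_i\|$ by at least one. There are at least $|G_i|/(2r)$ such sets, and $|G_i|+\|F_i\|\le(1+c_0)|G_i|$ by Fact~\ref{f:sparse}. Hence this quantity decreases geometrically, and $L=O(\log n)$.

Consider a node with more than one child. Unless it arises in Case~2(a), it has two children, both of degree at most $d$, and so it is low. In Case~2(a), its children are a low node $y$ and some neighbours of $y$, so there are at most $D+1$ of them. Each set $Q$ involved takes more than $|B|$ neighbours away from $y$ and adds fewer than $|B|$. So again the node is low. The degree of a node with one child is at most the degree of that child. This proves \ref{t1} and \ref{t2}. It also proves \ref{t3}, because all ancestors of a node with several children are low.

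For \ref{t4}, we add one link for each merge in Case~2(b), level by level. Suppose that $\alpha,\alpha'$ are merged. Their common neighbour $y$ is high, so we may regard it as a vertex of $G$. We link a neighbour of $y$ in the class of $\alpha$ to a neighbour of $y$ in the class of $\alpha'$, and call this a \emph{$y$-link}. By induction on the level, all classes become connected.

It remains to choose the endvertices. Every link joins two classes that were distinct until then, so the links form a forest. The earlier $y$-links that meet the class of $\alpha$ form a forest on the neighbours of $y$ in that class. Hence one of these neighbours is incident with at most one $y$-link, and we choose it. We do the same for $\alpha'$. In this way, no vertex gets more than two $y$-links for any $y$.

Now let $u\in V(G)$, and let $i$ be the first level at which $u$ gets a link. Then $x_i(u)$ is low. If $u$ gets a $y$-link at a level $j\ge i$, then $x_j(y)$ is high. By \ref{t2} and \ref{t3}, $x_i(y)$ is high as well and has class $\{y\}$. It is a neighbour of $x_i(u)$. So there are at most $D$ such $y$, and $u$ is incident with at most $2D$ links.

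Finally, an edge between high nodes comes from an edge $uv$ of $G$ such that the nodes of $u$ and $v$ were high on all earlier levels. Every move concerns an edge with a low endvertex, so this edge has never been deleted.
\end{proof}

\subsection{The Verifier}

We now describe a tower verifier $\CA$. Consider an arbitrary tower on a network $G$, with graphs $G_0,\ldots,G_L$. The record of a node $\alpha$ of level $i$ is read as follows, and $\alpha$ rejects if it is malformed.
\begin{itemize}
\item It contains a letter. The child of $\alpha$ that ends in this letter, if there is one, is the \emph{heir} of $\alpha$.
\item It contains a list of neighbours of $\alpha$. An edge of $G_i$ is \emph{live} if neither endvertex lists the other. Let $F_i$ be the spanning subgraph of $G_i$ formed by the live edges.
\item It may contain a \emph{description}. This consists of disjoint sets $C,B$ of words, two graphs $\Phi\subseteq\Gamma$ with vertex set $C\cup B$, and at most one move of $(\Phi,B)$. We require that $\alpha\in C$, that $|C|\le r$ and $|B|\le rd$, that $\Gamma[C]$ is connected, and that $B=N^\Gamma(C)$.
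\end{itemize}
The node $\alpha$ first makes two checks.
\begin{enumerate}[label=(V.\arabic*),leftmargin=*]
\item\label{v1} If $\alpha$ holds a description, then it has the same neighbours in $G_i$ as in $\Gamma$. Those in $C$ hold the same description, and those in $B$ hold none.
\item\label{v2} For every description held by $\alpha$ or by a neighbour, the live edges from $\alpha$ to $C\cup B$ are precisely the edges of $\Phi$ at $\alpha$.
\end{enumerate}
Suppose that these checks succeed at all nodes, and consider a description. Since $\Gamma[C]$ is connected, \ref{v1} implies that all elements of $C$ are nodes holding this description, that $B=N^{G_i}(C)$, and that no node in $B$ holds a description. We call $C$ a \emph{cell}. Distinct cells are disjoint and non-adjacent. By \ref{v2}, we have $\Phi=F_i[C\cup B]$.

A node in $B$ sees the descriptions of all cells with neighbourhood $B$. If $B=\emptyset$, then $C=V(G_i)$. So $\alpha$ can also make the following checks.
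\begin{enumerate}[label=(V.\arabic*),leftmargin=*,start=3]
\item\label{v3} Let $B$ be the neighbourhood of a cell, with $\alpha\in B$ or $B=\emptyset$. Then the cells with neighbourhood $B$ can be partitioned into groups such that each group has a union $Q$ of size at most $r$ and specifies exactly one move, and this move is safe for $(F_i[Q\cup B],B)$.
\item\label{v4} Let $i<L$, and let $\alpha\beta$ be a live edge. If a move contracts it, then $\alpha$ and $\beta$ have the same parent. If no move concerns it, then their parents are joined by a live edge.
\item\label{v5} If $i<L$ and $\alpha$ is incident with a live edge, then $\alpha$ is the heir of its parent or is joined to that heir by an edge that a move contracts.
\item\label{v6} If $i=0$, then all edges at $\alpha$ are live.
\end{enumerate}
The boundaried graphs in \ref{v3} have bounded size, so their safe moves can be looked up in a finite table.

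\begin{lem}\label{lem:sound}
If $\CA$ accepts some tower on $G$ with some records, then $G\in\CC$.
\end{lem}

\begin{proof}
We prove $F_i\in\CC$ by downward induction on $i$. This suffices, since $F_0$ is isomorphic to $G$ by \ref{v6}. The graph $F_L$ is $K_1$.

Let $i<L$, and let $F_i'$ be the result of performing in $F_i$ the moves of all cells of level $i$. By \ref{v4}, passing to parents is a well-defined mapping on $V(F_i')$ that takes edges to edges of $F_{i+1}$. By \ref{v5}, every non-isolated vertex of $F_i'$ is an heir or arises by contracting an edge at an heir. Since a node has at most one heir, the mapping is injective on these vertices. Thus $F_i'$ is isomorphic to a subgraph of $F_{i+1}$ together with some isolated vertices. By the induction hypothesis and Assumption~\ref{ass}, we have $F_i'\in\CC$. Now \ref{v3} and Lemma~\ref{lem:basic}(3) give $F_i\in\CC$.
\end{proof}

\begin{lem}\label{lem:complete}
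There is a constant $\rho$ such that for every network $G\in\CC$, the verifier $\CA$ accepts the tower of Section~\ref{sec:tower} with $\rho$-short records.
\end{lem}

\begin{proof}
Let $F_i$ be the graphs constructed there. Each low node lists the neighbours to which it is joined by an edge outside $F_i$, and high nodes list nothing. By Lemma~\ref{lem:good}, the live edges are exactly the edges of $F_i$.

The cells are the components $C$ of $G_i[Q]$ for the sets $Q$ treated in Case~3. Their nodes hold the true descriptions, with $\Gamma=G_i[C\cup B]$, and the move chosen for $Q$ is specified by the unique cell that its edge meets. The heir of a node is a child that is not idle, if there is one, and an arbitrary child otherwise.

Then \ref{v1}, \ref{v2} and \ref{v6} hold, because the sets $Q$ are pairwise non-adjacent and $F_0=G_0$. By \ref{p2}, the sets $Q$ provide the groups for \ref{v3}. A node has at most one child that is not idle, unless its children are the two endvertices of an edge contracted by a move. Together with the definition of $F_{i+1}$, this gives \ref{v4} and \ref{v5}.

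The record of a high node contains no word. That of a low node contains boundedly many bits and words, and these words are neighbours of the node or belong to its cell or to the neighbourhood of its cell. Cells are connected and consist of at most $r$ low nodes, so all these words are $r$-close to the node.
\end{proof}

\begin{proof}[Proof of the Certification Theorem~\ref{theo:main}]
Apply the Simulation Theorem to $\CA$. By Lemma~\ref{lem:sound}, the verifier $\CA^*$ accepts no network outside $\CC$. By Lemmas~\ref{lem:good} and~\ref{lem:complete}, it accepts every network in $\CC$ with certificates of $O(\log n)$ bits.
\end{proof}

\section{Deciding Membership}

For Theorem~\ref{theo:congest} we can afford polylogarithmic factors, so towers are not needed. Instead, the vertices of a branch set have to communicate quickly. In the \emph{part-wise minimum problem}, the network is partitioned into connected parts. Each vertex knows the name of its part and holds a value of $O(\log n)$ bits, and it has to learn the least value in its part. We use the following consequence of the shortcut construction of Ghaffari and Haeupler.

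\begin{theo}[\cite{gh21}]\label{theo:pa}
For every $q$ there is a randomised CONGEST algorithm that, on $K_q$-minor-free networks of diameter $\Delta$, solves the part-wise minimum problem with high probability in $\Delta\cdot(\log n)^{O(1)}$ rounds.
\end{theo}

\begin{proof}[Proof of the Decision Theorem~\ref{theo:congest}]
Let $G$ be the network. Using a breadth-first search tree, the vertices compute $n$ and a $2$-approximation of $\Delta$. They can then compute global sums, and announce a rejection, in $O(\Delta)$ rounds.

The algorithm maintains a minor $F$ of $G$, initially $G$ itself. It is represented by a partition of $V(G)$ into branch sets, each named by its least identifier, and by a flag on each deleted edge. We maintain two invariants: $F\in\CC$ if and only if $G\in\CC$, and every vertex of $F$ of degree greater than $2d$ has a branch set of size one.

\claim{1} A CONGEST round on $F$ can be simulated in $\Delta\cdot(\log n)^{O(1)}$ rounds on $G$. The simulation either is correct or rejects, and if $G\in\CC$, then with high probability it does not reject.

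\cproof All vertices of a branch set keep the same state. A branch set of size one receives its messages directly. A larger one has at most $2d$ neighbours in $F$, so its vertices learn all incoming messages, tagged with the names of their senders, by $O(1)$ part-wise minimum computations. Random bits are distributed in the same way.

As $G$ may have a $K_q$-minor, we stop the algorithm of Theorem~\ref{theo:pa} at its time bound and test the output. Make all values distinct by appending identifiers. Each vertex checks that its output is at most its own value and equals the outputs of its neighbours in the same part. Then at most one vertex in each part has its own value as output, and the outputs are correct exactly if every part has such a vertex. We count these vertices globally and compare with the number of parts, which is the number of vertices whose identifier names their part. If a test fails, we reject.\uend

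The algorithm runs $O(\log n)$ \emph{phases}, each consisting of $O(1)$ rounds on $F$. In a phase, every non-isolated vertex of $F$ of degree at most $d$ marks itself independently with probability $1/2$. A \emph{cell} is now a component with at most $r$ vertices of the subgraph induced by the marked vertices. Each cell $C$ determines $B:=N^F(C)$, asks the vertices of $B$ for the edges among them, and sends $F[C\cup B]$ to the vertex of $B$ with the least name.

This vertex considers the unions $Q$ of cells with neighbourhood $B$ such that $|Q|\le r$ and $(F[Q\cup B],B)$ has a safe move. It selects a largest family of pairwise disjoint such sets and orders one safe move for each. A cell with $B=\emptyset$ performs a safe move on its own if it has one. After the last phase, the algorithm accepts if and only if $F$ has no edges.

The first invariant is preserved by Lemma~\ref{lem:basic}(3). The second is preserved because the contracted edges form a matching on vertices of degree at most $d$. Edgeless graphs belong to $\CC$, so no network outside $\CC$ is ever accepted.

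Now let $G\in\CC$, and consider a phase at whose start $F$ has $m$ non-isolated vertices. Apply the Packing Lemma~\ref{lem:pack} to the subgraph they induce. By Corollary~\ref{cor:move}, each of the resulting sets $Q$ admits a safe move with boundary $N(Q)$. With probability at least $p:=2^{-r(d+1)}$, all vertices of $Q$ and none of $N(Q)$ are marked. In that event $Q$ is a union of cells with neighbourhood $N(Q)$, by \ref{p2}. Hence the expected number of moves is at least
\[
\frac{pm}{2r}\ge\frac{p}{2rc_0}\,\|F\|.
\]
Every move removes an edge. So the expected number of edges drops by a constant factor in each phase, and after $O(\log n)$ phases $F$ is edgeless with high probability.
\end{proof}

\section{Conclusions}

We have shown that membership in any minor-closed class can be certified with $O(\log n)$ bits per vertex, and decided in a number of rounds within a polylogarithmic factor of the diameter. Neither the verifier nor the algorithm refers to surfaces, vortices or tree decompositions. All they know about the class is a finite table of safe moves.

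Our proof gives no explicit bound on the constants, because Claim~1 in the proof of Lemma~\ref{lem:qc} rests on well-quasi-ordering. It would be interesting to know whether $H$-minor-free graphs can be certified with $|H|^{O(1)}\log n$ bits.

Another question concerns classes defined by excluded topological minors. The Packing Lemma fails for them, since they may contain expanders of bounded degree, so a different kind of witness would be needed for such parts of a graph.

\end{document}
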